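# Communication–Space Tradeoffs for Decision Problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that bounding the players' memory can raise the two-party communication cost of an explicit total Boolean function almost quadratically. Our functions have deterministic protocols with $N+1$ bits of communication, yet communication $C$ and space $S$ must satisfy $CS=\Omega(N^2/\log N)$. The bound holds for quantum protocols, which answers a question of Klauck, Špalek and de Wolf. Against randomized protocols it holds with input length $n=O(N^2)$, so polylogarithmic memory raises the cost from $O(\sqrt n)$ to $\widetilde\Omega(n)$. Both bounds extend to cumulative memory, where they are optimal up to a constant factor.

The main technical result is that protocols with few rounds and unlimited memory have only exponentially small advantage on these functions.

## 1 Introduction

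Must two players talk more if they cannot remember what they have said? Lam, Tiwari and Tompa [LTT92] began the study of this question in restricted models. Beame, Tompa and Yan [BTY94] proved tradeoffs for unrestricted classical protocols, including $CS=\Omega(n^2)$ for matrix–vector multiplication. Quantum tradeoffs followed in [KŠdW07, Kla04].

All these results concern functions with many output bits. Their proofs cut the protocol into slices and show that each slice produces only about $S$ correct outputs, which says nothing when there is a single output. Klauck, Špalek and de Wolf [KŠdW07] asked for a quantum communication–space tradeoff for a decision problem.

Counting arguments give non-explicit examples, and explicit ones when $S$ is below roughly $\log n$. For larger $S$ we know of no earlier polynomial tradeoff for an explicit Boolean function, even against deterministic protocols. The question is therefore:

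> *Is there an explicit decision problem whose communication cost grows polynomially when the players have only $n^{\varepsilon}$ bits, or qubits, of memory?*

### 1.1 Our results

We answer this with a problem that we call *Iterated Hashing*. Alice and Bob hold keys of hash functions. They build an $N$-bit string by taking turns to append a one-bit hash of the whole string so far. The answer is one further hash of the finished string.

Two choices of hash families give two total functions, $F_N$ and $F_N^*$. Both are computable in polynomial time, and both have deterministic protocols with communication $N+1$ and space $O(N)$.

**Quantum protocols need memory.**

**Theorem 1.1 (Quantum tradeoff).** *The function $F_N^*$ has $O(N^4)$ input bits. Every bounded-error quantum protocol for it with communication $C$ and space $S$ satisfies $CS=\Omega(N^2/\log N)$.*

**Classical protocols with little memory need nearly linear communication.**

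**Theorem 1.2 (Classical tradeoff).** *The function $F_N$ has $n=\Theta(N^2)$ input bits and deterministic communication complexity $O(\sqrt n)$. Every bounded-error public-coin protocol for it with communication $C$ and space $S$ satisfies $CS=\Omega(n/\log n)$.*

Both bounds hold for uniformly random inputs, and for any advantage above $2^{-N/60}$. They also hold for the *cumulative memory* $W$, the sum of the memory sizes over all rounds, which is $O(CS)$.

**The gap in cumulative memory is the largest possible.**

**Theorem 1.3 (Optimality).** *Every function with deterministic communication complexity at most $N$ has a deterministic protocol with cumulative memory $O(N^2/\log N)$.*

### 1.2 Discussions and open questions

**Beyond the input length.** Our bounds on $C$ stay below $n$. A bound $C\ge n^{1+\varepsilon}$ at logarithmic space, for a function in P, would give a polynomially superlinear length bound for polynomial-size branching programs. That is a long-standing open problem; see [BSSV03]. Theorem 1.2 reaches linear communication up to logarithmic factors.

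**Larger gaps and other functions.** Theorem 1.3 limits cumulative memory, but $C$ might still be superpolynomial in $N$ for some explicit function when $S$ is small. We leave this open. We also leave open a quantum bound at input length $O(N^2)$, and tradeoffs for standard problems such as matrix product verification.

### 1.3 Related work

Brody et al. [BCP+13] study players with bounded memory and unlimited local computation. They prove memory hierarchy theorems, and communication bounds for non-Boolean functions. Memoryless protocols are studied in [PSS14, AP21] with respect to message length, and in [CKL17] with respect to information cost.

In the query model, tradeoffs with short outputs appear in [HHL26, GJX26, MZ26]. Such bounds do not transfer to communication, where a player may compute any function of her entire input. We do use one technique from this line. Hao, Huang and Liu [HHL26] feed a long intermediate result to a second, independent random function, so that a short answer requires knowing the long one. They call this two-oracle recording, and our final hash has the same role.

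Our round bounds belong to the study of pointer chasing [NW93, KNTZ07, JRS02]. From the quantum papers we take the device of keeping inputs in superposition.

## 2 Technical overview

**From small memory to few rounds (step 1).** Cut a protocol after every $d$-th round, guess the memory at each cut, and run all the pieces simultaneously. The result has $d$ rounds. For the best offset of the cuts, its advantage falls by a factor of only $2^{O(W/d)}$.

Guessing intermediate states goes back to Nepomnjaščiĭ [Nep70]. The choice of offset is the argument of Alwen, Blocki and Pietrzak [ABP17] for pebbling depth-robust graphs. The quantum substitute for guessing is postselected teleportation, as in [TD04].

We therefore need a function of communication cost $N$ on which $d\approx N/\log N$ rounds give advantage $2^{-\Omega(N)}$. Ordinary pointer chasing fails, because guessing one short pointer skips half of the rounds. In Iterated Hashing every bit depends on the entire history.

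**From the output bit to the whole string (step 2).** Suppose Bob can predict Alice's hash function at a point $z$. Unless much of her key has been communicated, we show that Alice can then guess $z$. Applied to the final hash, this reduces the decision problem to guessing all $N$ bits.

**Guessing the string takes many rounds (step 3).** Let $\alpha_j$ and $\beta_j$ be the probabilities with which Alice and Bob can guess the first $j$ bits. If bit $j$ is Alice's, the principle of step 2 gives
$$\beta_j\le \tfrac34\beta_{j-1}+\mathrm{poly}(N)\,\alpha_{j-1}.$$
It follows that $\max_j1.1^j\alpha_j$ and $\max_j1.1^j\beta_j$ are always within a polynomial factor of each other. Sending a message does not help the sender, so each round multiplies both by at most $\mathrm{poly}(N)$.

For $F_N$ the individual keys are short enough to be sent in full. We charge for this by raising transcript probabilities to a power slightly below one.

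## 3 Preliminaries

Logarithms are to base 2, $N$ is sufficiently large, and Hilbert spaces are finite-dimensional. We use three standard facts.

**Fact 3.1 ([KRS09]).** *For positive semidefinite $\rho_z$, the maximum of $\sum_z\operatorname{tr}(Q_z\rho_z)$ over POVMs $\{Q_z\}$ equals $\min\{\operatorname{tr}\sigma:\sigma\succeq\rho_z\text{ for all }z\}$.*

**Fact 3.2 ([Dou66]).** *If $PP^\dagger\preceq c\,LL^\dagger$, then $P=LD$ for some $D$ with $\|D\|^2\le c$.*

**Fact 3.3 ([AD69]).** *For $\sigma,\tau\succeq0$ there is an operator $\sigma{:}\tau\succeq0$ such that*
$$\langle v,(\sigma{:}\tau)v\rangle=\min_{v_1+v_2=v}\big(\langle v_1,\sigma v_1\rangle+\langle v_2,\tau v_2\rangle\big).$$

In particular, $\sigma{:}\tau\preceq\sigma$ and $\sigma{:}\tau\preceq\tau$. If $0\preceq\rho\preceq\sigma$ and $\rho\preceq\tau$, then $\rho\preceq2(\sigma{:}\tau)$, because $\langle v,\rho v\rangle\le2\langle v_1,\rho v_1\rangle+2\langle v_2,\rho v_2\rangle$.

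We also need a form of the noncommutative Khintchine inequality [LP91], and include a proof.

**Lemma 3.4.** *Let $X_z$ be Hermitian with $\sum_zX_z^2\preceq I$. Let $\chi(z)$ be $2k$-wise independent uniform signs, and put $Y=\sum_z\chi(z)X_z$. Then $\mathbb E\,Y^{2k}\preceq(4k)^kI$.*

*Proof.* We may take the signs to be fully independent. For a vector-valued function $f$ of the signs, write $f_J$ for its Fourier coefficients and $\|f\|$ for its $L^2$ norm. Multiplication by $Y$ equals $U+U^\dagger$, where $(Uf)_J=\sum_{z\in J}X_zf_{J\setminus z}$. If $f$ has degree at most $e$, Cauchy–Schwarz gives
$$\|Uf\|^2\le(e+1)\sum_J\sum_z\|X_zf_J\|^2\le(e+1)\|f\|^2 .$$
Since $U^\dagger f$ also has degree at most $e$,
$$\|U^\dagger f\|^2=\langle f,UU^\dagger f\rangle\le\sqrt{e+1}\,\|f\|\,\|U^\dagger f\|.$$
Hence $\|Yf\|\le2\sqrt{e+1}\|f\|$. Applying this $k$ times to a constant vector $v$ gives $\mathbb E\|Y^kv\|^2\le(4k)^k\|v\|^2$. ∎

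**Hash families.** We use two families of functions $h_p:\{0,1\}^N\to\{0,1\}$. Shorter arguments are padded with zeros, and we write $\chi_p(z)=(-1)^{h_p(z)}$.

- $\mathsf{Poly}_k$. The key $p$ is a polynomial of degree less than $2k$ over $\mathrm{GF}(2^N)$, and $h_p(z)$ is the first bit of $p(z)$. For a uniform key, the signs $\chi_p(z)$ are uniform and $2k$-wise independent.
- $\mathsf{Pow}_k$ [AGHP92]. The key is $(\gamma,\delta)\in\mathrm{GF}(2^{7k+N})^2$, and $h_p(z)=\mathrm{Tr}(\delta\gamma^z)$, with $z$ read as an integer. For a uniform key and any nonempty set $J$,
$$0\le\mathbb E\prod_{z\in J}\chi_p(z)=\Pr_\gamma\Big[\sum_{z\in J}\gamma^z=0\Big]\le2^{-7k}.\tag{1}$$

## 4 Our model of computation

In the standard model [BTY94, KŠdW07], the players are two parts of one circuit. Each part may read its own input at any time. At most $S$ bits or qubits are in use at once, and $C$ wires cross between the parts. We prove our lower bounds in a stronger model.

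**Definition 4.1 (Relay protocol).** A relay protocol has steps $1,\dots,T$. Alice performs the odd steps and Bob the even ones. Step $t$ applies a quantum channel, depending arbitrarily on $t$ and on that player's input, from registers $M_{t-1}E_t$ to a register $M_t$ of $s_t$ qubits. The register $M_0$ is empty and $M_T$ is the output bit. The registers $E_1,\dots,E_T$ start in any joint state independent of the inputs. The *cumulative memory* is $W=\sum_ts_t$.

In a classical relay protocol, the $M_t$ hold bits and all steps see the same public random string.

A pair of communicating circuits gives a relay protocol in which the players pass their combined memory back and forth. It has $T=O(C)$ and $s_t=O(S)$, so
$$W=O(CS).\tag{2}$$
The same simulation applies to the model of [BCP+13].

A *$d$-message protocol* is an ordinary protocol with unlimited memory and $d$ alternating messages of fixed lengths, the last of which is the output bit. It may use public coins and, in the quantum case, prior entanglement.

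The *advantage* of a protocol is $\Pr[\text{correct}]-\Pr[\text{wrong}]$ on uniformly random inputs.

## 5 Predicting a hash value implies guessing its argument

For classical protocols, the following tail bound will suffice.

**Lemma 5.1.** *Let $c$ be a real vector with $\|c\|_\infty\le\alpha$ and $\|c\|_1\le\beta$. For a uniform key $p$ of $\mathsf{Pow}_k$,*
$$\Pr\Big[\sum_zc_z\chi_p(z)>\beta/4+32k\alpha\Big]\le4^{-k}.$$

*Proof.* We use the moment calculation of [Raz05]. Assume $c\ne0$ and expand the $2k$-th moment of the sum. The terms in which every $z$ occurs an even number of times add up to the moment for independent signs. By Lemma 3.4, this is at most $(4k\|c\|_2^2)^k\le(4k\alpha\beta)^k$. By (1), the other terms contribute at most $2^{-7k}\beta^{2k}$.

The square of the threshold is at least $32k\alpha\beta$ and at least $\beta^2/16$. Markov's inequality bounds the probability by $2\cdot8^{-k}\le4^{-k}$. ∎

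For the quantum version, let $\mathcal P$ be the key set of $\mathsf{Poly}_k$, and let Alice's space contain a key register with basis $\mathcal P$. Write $\Pi_p$ for the projector onto key $p$, and put $\hat\chi_z=\sum_p\chi_p(z)\Pi_p$. The next definition expresses that little of the key has left her side.

**Definition 5.2.** An operator $\tau$ on Alice's space is *$\Gamma$-spread* if there are a linear map $L$ into that space and an operator $\omega$ such that
$$\tau=LL^\dagger,\qquad L^\dagger\Pi_pL\preceq\omega/|\mathcal P|\ \text{ for all }p,\qquad\operatorname{tr}\omega\le\Gamma.$$

In the following lemma, $\rho_z$ will be Alice's state on the event that the argument is $z$. The operator $\rho_z^b$ will be the part of that state on which Bob predicts the bit $b$.

**Lemma 5.3.** *Let $z$ range over a subset of $\{0,1\}^N$. Let $\rho_z^0,\rho_z^1\succeq0$ satisfy $\rho_z^0+\rho_z^1\preceq\rho_z\preceq\tau$, where $\sum_z\operatorname{tr}\rho_z=1$ and $\tau$ is $\Gamma$-spread with $\Gamma\le4^{k-N-1}$. Put*
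$$\alpha=\max_{\text{POVM }Q}\sum_z\operatorname{tr}(Q_z\rho_z),\qquad\beta=\sum_z\operatorname{tr}(\rho_z^0+\rho_z^1).$$
*Then for every $0<\varepsilon\le1$,*
$$\Delta:=\sum_z\operatorname{tr}\big(\hat\chi_z(\rho_z^0-\rho_z^1)\big)\le\varepsilon\beta+96k\alpha/\varepsilon .$$

*Proof.* We first find an upper bound on all the $\rho_z$ that is spread and has small trace. By Fact 3.1, some $\sigma_0$ of trace $\alpha$ dominates every $\rho_z$. Let $\sigma=2(\sigma_0{:}\tau)$. By Fact 3.3,
$$\rho_z\preceq\sigma\preceq2\tau,\qquad\operatorname{tr}\sigma\le2\alpha.$$
By Fact 3.2, $\sigma^{1/2}=LD$ with $\|D\|^2\le2$. With $\omega'=D^\dagger\omega D$, this gives
$$\sigma^{1/2}\Pi_p\sigma^{1/2}\preceq\omega'/|\mathcal P|,\qquad\operatorname{tr}\omega'\le2\Gamma.\tag{3}$$

Let $X_z^b=\sigma^{-1/2}\rho_z^b\sigma^{-1/2}$, taking the inverse on the support, and let $X_z=X_z^0-X_z^1$. We have $X_z^b\succeq0$ and $X_z^0+X_z^1\preceq I$. Hence $\|X_z\|\le1$ and
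$$X_z^2\preceq2(X_z^0)^2+2(X_z^1)^2\preceq2(X_z^0+X_z^1).$$
It follows that $\sum_z\operatorname{tr}(\sigma X_z^2)\le2\beta$.

Next we normalize the $X_z$. Set $\theta=4\sqrt k$ and $\nu=\varepsilon/(2\theta)$, and define
$$G=I+\nu^2\sum_zX_z^2,\qquad\tilde X_z=\nu\,G^{-1/2}X_zG^{-1/2},\qquad Y_p=\sum_z\chi_p(z)\tilde X_z.$$
Then $\|G\|\le2^{N+1}$. Since $G^{-1}\preceq I$, we have $\sum_z\tilde X_z^2\preceq G^{-1/2}(G-I)G^{-1/2}\preceq I$.

With $\xi_p=G^{1/2}\sigma^{1/2}\Pi_p\sigma^{1/2}G^{1/2}$,
$$\nu\Delta=\sum_p\operatorname{tr}(\xi_pY_p),\qquad\sum_p\operatorname{tr}\xi_p=\operatorname{tr}(\sigma G)\le2\alpha+2\nu^2\beta.$$
By (3) and Lemma 3.4,
$$\sum_p\operatorname{tr}\big(\xi_p(Y_p/\theta)^{2k}\big)\le\operatorname{tr}\big(G^{1/2}\omega'G^{1/2}\,\mathbb E_p(Y_p/\theta)^{2k}\big)\le2^{N+2}\,\Gamma\,4^{-k}\le2^{-N}.$$
A uniformly random guess shows that $2^{-N}\le\alpha$. Finally, $y\le\theta+\theta(y/\theta)^{2k}$ for every real $y$, so
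$$\Delta\le\frac\theta\nu\,(3\alpha+2\nu^2\beta)=96k\alpha/\varepsilon+\varepsilon\beta.\qquad∎$$

## 6 Iterated Hashing and upper bounds

**Definition 6.1 (Iterated Hashing).** The input consists of *inner keys* $p_1,\dots,p_N$ and an *outer key* $g$. Alice holds $g$ and the $p_j$ with $j$ odd, and Bob holds the rest. Starting from the empty string $z_0$, let
$$z_j=z_{j-1}\,\|\,h_{p_j}(z_{j-1}),\qquad j=1,\dots,N.$$
The output is $h_g(z_N)$. There are two instances.

- $F_N$ has $k=100N$, inner keys from $\mathsf{Pow}_k$, and an outer key from $\mathsf{Poly}_k$. Its input has $1602N^2$ bits.
- $F_N^*$ has $k=2N^2$ and all keys from $\mathsf{Poly}_k$. Its input has $4N^3(N+1)$ bits.

The players can announce the bits in turn while storing $z_j$. Horner's rule and repeated squaring evaluate each hash in space $O(N)$. This gives $C=N+1$ and $S=O(N)$.

Constant memory also suffices, at exponential cost in communication. For each $z\in\{0,1\}^N$ in a fixed order, Alice says whether $z$ agrees with her inner keys and has $h_g(z)=1$. Bob accepts if some such $z$ also agrees with his keys.

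*Proof of Theorem 1.3.* Take a binary protocol tree of depth at most $N$. The relay register holds the current node, together with the sender's moves at all of the sender's nodes in the top $\lfloor\log N\rfloor$ levels of its subtree. This takes $O(N)$ bits. The receiver descends those levels and writes the same information for the new node. A leaf is reached after $O(N/\log N)$ steps. ∎

## 7 The round bound for guessing the string

Call a $d$-message protocol *shallow* if $d\le N/(100\log N)$ and its total communication $K$ is at most $N^2$. Write $x_j$ and $y_j$ for Alice's and Bob's keys among $p_1,\dots,p_j$. Together they determine $z_j$. Both settings use the following recurrence.

**Lemma 7.1.** *Let $\Lambda\ge1$ and $\kappa_t\ge1$. Suppose nonnegative numbers $\alpha_j(t),\beta_j(t)$, for $0\le j\le N$ and $0\le t\le d$, satisfy:*

1. *$\alpha_0(t)=\beta_0(t)$, and $\alpha_j(0),\beta_j(0)\le0.6^{\lfloor j/2\rfloor}$.*
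2. *For odd $j$, $\alpha_j(t)\le\alpha_{j-1}(t)$ and $\beta_j(t)\le\frac34\beta_{j-1}(t)+\Lambda\alpha_{j-1}(t)$. For even $j\ge2$, the same holds with $\alpha$ and $\beta$ exchanged.*
3. *If Alice sends message $t$, then $\alpha_j(t)\le\kappa_t\alpha_j(t-1)$. If Bob sends it, the same holds for $\beta$.*

*Then $\alpha_N(d)\le1.1^{1-N}(14\Lambda)^d\prod_t\kappa_t$.*

*Proof.* Fix $t$, and put $\bar\alpha=\max_j1.1^j\alpha_j(t)$ and $\bar\beta=\max_j1.1^j\beta_j(t)$.

Let $j$ attain $\bar\beta$. If $j=0$, then $\bar\beta\le\bar\alpha$. Otherwise let $i$ be the odd element of $\{j-1,j\}$. Condition 2 gives $\beta_j\le\beta_i\le\frac34\beta_{i-1}+\Lambda\alpha_{i-1}$. Thus $\bar\beta\le1.21(\frac34\bar\beta+\Lambda\bar\alpha)$, and so $\bar\beta\le14\Lambda\bar\alpha$.

The same argument gives $\bar\alpha\le14\Lambda\bar\beta$. There the initial case is $j\le1$, in which $\bar\alpha\le1.1\bar\beta$.

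By condition 3, message $t$ therefore multiplies $\max(\bar\alpha,\bar\beta)$ by at most $14\Lambda\kappa_t$. By condition 1, its initial value is at most $1.1$. ∎

### 7.1 The classical bound

**Theorem 7.2.** *For every deterministic shallow protocol on the inputs of $F_N$, with transcript $\pi$,*
$$\mathbb E\max_z\Pr[z_N=z\mid\pi,x_N]\le2^{-N/10}.$$

*Proof.* Put $\lambda=1/k$. The inputs producing a transcript $\pi$ of the first $t$ messages form a rectangle. Hence
$$q_j:=\Pr[\pi\mid x_j,y_j]=u(\pi,x_j)\,v(\pi,y_j),$$
where $u$ and $v$ are the probabilities that random completions of $x_j$ and $y_j$ lie in the two sides of the rectangle. Define
$$\alpha_j(t)=\sum_\pi\mathbb E_{x_j}\max_z\mathbb E_{y_j}\big[q_j^{1-\lambda}\mathbf 1\{z_j=z\}\big],$$
where both expectations are uniform. Define $\beta_j(t)$ by exchanging $x_j$ and $y_j$. We verify the conditions of Lemma 7.1.

*Condition 1.* The two definitions agree at $j=0$. At $t=0$ we have $q_j=1$. By (1), each of the other player's bits takes a prescribed value with probability at most $0.6$, given all earlier keys.

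*Condition 3.* Let Alice send a message $m$ of $\ell_t$ bits. This leaves $v$ unchanged, and $u(\pi m,x_j)=r_m\,u(\pi,x_j)$ with $\sum_mr_m=1$. By concavity, $\sum_mr_m^{1-\lambda}\le2^{\lambda\ell_t}$. So we may take $\kappa_t=2^{\lambda\ell_t}$. Bob's messages are symmetric.

*Condition 2.* Let $j$ be odd; the even case is symmetric. Then $y_j=y_{j-1}$ and $q_j=q_{j-1}\,r(p_j)$, where $r\ge0$ depends only on $(\pi,x_{j-1})$ and $\mathbb E_p\,r(p)=1$. We may ignore terms with $u(\pi,x_{j-1})=0$. Since $\mathbb E_p\,r(p)^{1-\lambda}\le1$ and $z_j$ determines $z_{j-1}$, we get $\alpha_j\le\alpha_{j-1}$.

Let $\hat z\|\hat b$, a function of $(\pi,y_j)$, attain the maximum in the definition of $\beta_j$. Fix $\pi$ and $x_{j-1}$, and put
$$\begin{aligned}
c_z&=\mathbb E_{y_j}\big[q_{j-1}^{1-\lambda}\,\mathbf 1\{z_{j-1}=\hat z=z\}(-1)^{\hat b}\big],\\
\beta'&=\mathbb E_{y_j}\big[q_{j-1}^{1-\lambda}\,\mathbf 1\{z_{j-1}=\hat z\}\big],\\
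\alpha'&=\max_z\mathbb E_{y_j}\big[q_{j-1}^{1-\lambda}\,\mathbf 1\{z_{j-1}=z\}\big].
\end{aligned}$$
Then $\|c\|_1\le\beta'$ and $\|c\|_\infty\le\alpha'$. The contribution of $(\pi,x_{j-1})$ to $\beta_j$ is
$$\tfrac12\,\mathbb E_p\Big[r(p)^{1-\lambda}\Big(\beta'+\sum_zc_z\chi_p(z)\Big)\Big].\tag{4}$$

Let $\mathcal B$ be the set of keys on which the inner sum exceeds $\beta'/4+32k\alpha'$. On $\mathcal B$ that sum is still at most $\beta'$. By Hölder's inequality and Lemma 5.1,
$$\mathbb E_p\big[r^{1-\lambda}\mathbf 1_{\mathcal B}\big]\le(\mathbb E\,r)^{1-\lambda}\Pr[\mathcal B]^\lambda\le\tfrac14 .$$
This holds however much the transcript reveals about $p_j$. So (4) is at most $\frac34\beta'+16k\alpha'$.

Summing over $\pi$ and averaging over $x_{j-1}$ turns $\alpha'$ into $\alpha_{j-1}$, and $\beta'$ into at most $\beta_{j-1}$. Condition 2 follows with $\Lambda=16k$.

Lemma 7.1 and $\log1.1>0.137$ now give
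$$\alpha_N(d)\le1.1^{1-N}(224k)^d\,2^{K/k}\le1.1\cdot2^{(-0.137+0.02+0.01)N}\le2^{-N/10}.$$
The quantity in the theorem is $\alpha_N(d)$ with $q_N$ in place of $q_N^{1-\lambda}$. Since $q_N\le1$, it is no larger. ∎

### 7.2 The quantum bound

Fix a shallow quantum protocol on the inputs of $F_N^*$. We purify it, so that it starts from a pure shared state $|\phi\rangle$ and applies isometries controlled by the keys.

In *experiment $j$*, the keys $p_1,\dots,p_j$ are sampled classically. Each remaining key, including $g$, is held by its owner in uniform superposition. Let $\alpha_j(t)$ be the best probability with which Alice can name $z_j$ after $t$ messages of experiment $j$, knowing $x_j$ and measuring all her registers. Define $\beta_j(t)$ likewise for Bob.

Measuring a key register commutes with the protocol. Experiment $j$ is therefore experiment $j-1$ followed by a measurement of $p_j$.

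**Lemma 7.3.** *Fix $j$, $t$, $x_j$ and one of Alice's superposed key registers. Her state after $t$ messages, averaged over $y_j$, is dominated by an operator that is $8^K$-spread with respect to that register.*

*Proof.* Say that $K'\le K$ qubits have been sent. Expand each in the computational basis, as in [Yao93, Kre95]. On classical inputs $(x,y)$ the joint state is
$$\sum_{\pi\in\{0,1\}^{K'}}\big(A_\pi(x)\otimes B_\pi(y)\big)|\phi\rangle ,$$
where all $A_\pi(x)$ and $B_\pi(y)$ are contractions.

Let $x'$ range over the set $\mathcal X$ of values of Alice's superposed keys, and put
$$\tilde A_\pi=|\mathcal X|^{-1/2}\sum_{x'}|x'\rangle\otimes A_\pi(x_j,x').$$
Then $\|\Pi_p\tilde A_\pi\|^2\le1/|\mathcal P|$. Let $\phi_A$ be Alice's marginal of $|\phi\rangle$. For every $y$, Cauchy–Schwarz shows that her state is dominated by
$$\tau=2^{K'}\sum_\pi\tilde A_\pi\phi_A\tilde A_\pi^\dagger.$$
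Tracing out Bob's superposed keys just averages over their values, so $\tau$ dominates the state in the lemma.

We have $\tau=LL^\dagger$ for the map $L\big((v_\pi)_\pi\big)=2^{K'/2}\sum_\pi\tilde A_\pi\phi_A^{1/2}v_\pi$. By Cauchy–Schwarz again,
$$\|\Pi_pLv\|^2\le\frac{4^{K'}}{|\mathcal P|}\sum_\pi\|\phi_A^{1/2}v_\pi\|^2.$$
So we may take $\omega=4^{K'}\bigoplus_\pi\phi_A$, which has trace $8^{K'}$. ∎

Since $K\le N^2$ and $k=2N^2$, we have $8^K\le4^{k-N-1}$, as Lemma 5.3 requires.

**Theorem 7.4.** *Every shallow quantum protocol on the inputs of $F_N^*$ has $\alpha_N(d)\le2^{-N/10}$.*

*Proof.* We again verify the conditions of Lemma 7.1.

Condition 1 holds because $\alpha_0=\beta_0=1$, and each player's initial state is independent of the other's keys. Condition 3 holds with $\kappa_t=1$, because the sender only applies a local isometry and gives up qubits.

For condition 2, let $j$ be odd; the even case is symmetric. Alice can measure $p_j$ herself, so $\alpha_j\le\alpha_{j-1}$.

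Now perform Bob's optimal measurement for experiment $j$ inside experiment $j-1$. This is possible because $y_j=y_{j-1}$. Fix $x_{j-1}$. Let $\rho_z$ be Alice's subnormalized state on the event $z_{j-1}=z$. Let $\rho_z^b$ be her subnormalized state on the event that $z_{j-1}=z$ and Bob outputs $z\|b$. By Lemma 7.3, these operators satisfy the hypotheses of Lemma 5.3 for the register $p_j$. Call the resulting quantities $\alpha'$, $\beta'$ and $\Delta$.

Bob is right when, in addition, measuring $p_j$ gives $h_{p_j}(z)=b$. Taking $\varepsilon=\frac12$, his success probability is
$$\sum_{z,b}\operatorname{tr}\Big(\frac{I+(-1)^b\hat\chi_z}{2}\,\rho_z^b\Big)=\frac{\beta'+\Delta}{2}\le\tfrac34\beta'+96k\alpha' .$$
Averaging over $x_{j-1}$ turns $\alpha'$ into $\alpha_{j-1}$, and $\beta'$ into at most $\beta_{j-1}$. So condition 2 holds with $\Lambda=96k$.

Since $14\Lambda\le N^3$, Lemma 7.1 gives $\alpha_N(d)\le1.1\cdot2^{(-0.137+0.03)N}\le2^{-N/10}$. ∎

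## 8 The round bound for the output bit

**Theorem 8.1.** *Every shallow randomized protocol for $F_N$, and every shallow quantum protocol for $F_N^*$, has advantage at most $2^{-N/30}$.*

### 8.1 The classical bound

By averaging, we may assume that the protocol is deterministic. Condition on the transcript $\pi$ and on $x_N$. By the rectangle property, $g$ and $z_N$ are then independent. Let $b$ be the output bit, and put
$$c_z=(-1)^b\Pr[z_N=z\mid\pi,x_N],\qquad\alpha'=\|c\|_\infty.$$
The conditional advantage is the conditional expectation of $\sum_zc_z\chi_g(z)$. This sum is at most 1, and $\|c\|_2^2\le\alpha'$.

Set $\theta=2\sqrt k\,2^{N/100}$. Call $g$ *bad* for $(\pi,x_N)$ if the sum exceeds $\theta\sqrt{\alpha'}$. By Lemma 3.4 and Markov's inequality, the fraction of bad keys is at most $(4k/\theta^2)^k=2^{-2N^2}$.

For each $x_N$ there are at most $2^{N^2}$ transcripts. Hence the actual key is bad for the actual transcript with probability at most $2^{-N^2}$. By Jensen's inequality and Theorem 7.2, the advantage is at most
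$$\theta\,2^{-N/20}+2^{-N^2}\le2^{-N/30}.$$

### 8.2 The quantum bound

The last message is the output bit, and its sender may keep a copy. So we may assume that Bob obtains the output by a measurement.

Run experiment $N$ and fix $x_N$. Let $\rho_z^b$ be Alice's subnormalized state on the event that $z_N=z$ and the output is $b$. Put $\rho_z=\rho_z^0+\rho_z^1$. By Lemma 7.3, we may apply Lemma 5.3 to the register $g$. Here $\beta=1$, and $\Delta$ is exactly the advantage conditioned on $x_N$.

Take $\varepsilon=2^{-N/20}$ and average over $x_N$. By Theorem 7.4, the advantage is at most
$$\varepsilon+96k\,\alpha_N(d)/\varepsilon\le(1+96k)\,2^{-N/20}\le2^{-N/30}.\qquad∎$$

## 9 The communication–space bound for Iterated Hashing

**Lemma 9.1.** *Let $d\ge2$ be even. A relay protocol with cumulative memory $W$ and advantage $\eta\ge0$ yields a $d$-message protocol with communication at most $W+d$ and advantage at least $4^{-W/d}\eta$. If the first protocol is classical, so is the second.*

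*Proof.* Choose a residue $i$ modulo $d$ with $\sum_{t\equiv i}s_t\le W/d$. Append fewer than $d$ steps that only forward the output bit, so that the last step $T'$ satisfies $T'\equiv i$. Call $t$ a *cut* if $1\le t<T'$ and $t\equiv i$. No appended step is a cut, so $s:=\sum_{\text{cuts }t}s_t\le W/d$.

Schedule step $t$ in the round of $\{1,\dots,d\}$ that is congruent to $t-i$, and give $E_t$ to the player who performs it. Since $d$ is even, all steps of a round belong to one player, and the players alternate.

If $t<T'$ is not a cut, then step $t+1$ lies in the next round, and $M_t$ is sent in the message between the two rounds. If $t$ is a cut, then $M_t$ is needed in round 1 but is produced only in round $d$. We supply it as follows.

*Classical case.* Public coins provide a uniform guess for $M_t$ at each cut. The player of round $d$ tests whether every computed $M_t$ equals its guess. By induction over the cuts, all tests pass exactly when all guesses equal the values in the original run. This has probability $2^{-s}$, for every input and every original random string.

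*Quantum case.* For each cut, the players share a maximally entangled state $|\Phi\rangle$ on two $s_t$-qubit registers $M_t'$ and $M_t''$. The player of round 1 uses $M_t'$ in place of $M_t$. At the end, the player of round $d$ tests whether $M_tM_t''$ is in the state $|\Phi\rangle$. The pieces between the cuts act on disjoint registers, and
$$\big(\langle\Phi|_{M_tM_t''}\otimes I\big)\big(I\otimes|\Phi\rangle_{M_t''M_t'}\big)=2^{-s_t}\,I_{M_t\to M_t'}.$$
So on every input, the branch in which all tests pass has probability $4^{-s}$ and has the original output distribution.

In both cases, the player of round $d$ announces the output if all tests pass, and a random bit otherwise. The advantage is at least $4^{-s}\eta$, and the messages have total length at most $W+d$. ∎

*Proof of Theorems 1.1 and 1.2.* Let $d$ be the largest even integer that is at most $N/(100\log N)$. Consider a classical relay protocol for $F_N$, or a quantum one for $F_N^*$, with advantage $\eta>2^{-N/60}$.

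Suppose that $W\le dN/120$. Then $W+d\le N^2$, so Lemma 9.1 gives a shallow protocol with advantage at least $2^{-N/60}\eta>2^{-N/30}$. This contradicts Theorem 8.1. Hence
$$W>dN/120=\Omega(N^2/\log N),$$
and (2) gives $CS=\Omega(N^2/\log N)$. The input lengths and the upper bounds were established in Section 6. ∎
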